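\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newenvironment{bew}{\medskip \noindent {\it Proof}:}{\hfill $\Box$\medskip}

\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\T{{\mathbb{T}}}
\def\A{{\mathbb{A}}}
\def\E{{\mathbb{E}}}
\def\P{{\mathbb{P}}}
\def\1{{\mathbf{1}}}
\newcommand{\dint}{{\operatorname{d}}}
\newcommand{\V}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{\textbf{The limit law of planar optimal matching for all powers $p>1$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ajtai, Koml\'os, and Tusn\'ady determined the order of the optimal matching cost of random points in the plane. Its fluctuations have so far been identified only for the quadratic cost, which can be linearized by the Poisson equation. We determine them on the flat torus for every power $p>1$, both for two samples and for one sample matched to the uniform measure. The relative fluctuations are of order $1/\log n$ and are asymptotically a multiple of a degenerate U-statistic that does not depend on $p$. This gives the exact asymptotics of the variance and convergence in Kolmogorov distance, with a rate, to a universal non-Gaussian law. The proof renormalizes the cost scale by scale along a parabolic Monge-Amp\`ere equation.
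\end{abstract}

\section{Introduction and results}

Let $X_1,\hdots,X_n$ be independent uniform points on the torus $\T=\R^2/\Z^2$, that is, the points of a homogeneous Poisson process conditioned on their number, and let $\mu_n$ be their empirical measure. Let $\nu_n$ be either the empirical measure of an independent uniform sample $Y_1,\hdots,Y_n$ (two-sample case) or the Lebesgue measure (one-sample case). We put $m=n/2$ in the first case and $m=n$ in the second. For $p>1$ we study
$$C_{n,p}=W_p^p(\mu_n,\nu_n)=\min_{\pi}\int \dist(x,y)^p\,\pi(\dint(x,y)),$$
where $\pi$ runs over the couplings of $\mu_n$ and $\nu_n$. In the two-sample case, $nC_{n,p}$ is the cost of the cheapest perfect matching between the samples.

Ajtai, Koml\'os, and Tusn\'ady \cite{AKT} discovered that $C_{n,p}$ is of order $(\log n/n)^{p/2}$. The logarithm appears because in the plane all scales between $n^{-1/2}$ and $1$ contribute to the cost. For $p=2$ the leading constant of the mean was predicted in \cite{CLPS} and established by Ambrosio, Stra, and Trevisan \cite{AST}. For other powers the problem is tied to a nonlinear equation of $p$-Laplace type (see \cite{ATV}), and the existence and a characterization of the constant were obtained only recently by Armegioiu, Goldman, Grotto, and Trevisan \cite{AGGT}.

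For many functionals of random points, the fluctuations around the mean are settled by the Malliavin-Stein bound of Peccati, Sol\'e, Taqqu, and Utzet \cite{PSTU} and its versions for the Kolmogorov distance
$$d_K(Y,Y')=\sup_{x\in\R}|\P(Y\leq x)-\P(Y'\leq x)|$$
due to Schulte \cite{Schulte} and Last, Peccati, and Schulte \cite{LPS}. These bounds are effective for U-statistics and for functionals in which a point has only local influence. The matching cost is neither, and its limit law for samples from the same distribution is among the open problems in \cite[Section 7]{Survey}. For $p=2$, Ledoux \cite{Ledoux} found the limit law of a smoothed version. Feng and Mordant \cite{FM} then solved the one-sample quadratic problem on tori of dimensions two to four, and Feng \cite{Feng} treated the higher dimensions. For general powers, concentration estimates in dimensions three and higher are given in \cite{DMT,GKT}. To our knowledge, in the plane neither a limit law nor the order of the variance has been known for any $p\neq2$.

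We settle both questions for all $p>1$. Let $g_k$, $k\in 2\pi\Z^2\setminus\{0\}$, be the real Fourier basis, so that $g_k$ and $g_{-k}$ are $\sqrt2\cos(k\cdot x)$ and $\pm\sqrt2\sin(k\cdot x)$ in some order. Put $\xi_n=\sqrt m\,(\nu_n-\mu_n)$ and
$$U_{n,K}=\sum_{|k|\leq K}\frac{\xi_n(g_k)^2-1}{|k|^2}.$$
Since $g_k^2+g_{-k}^2=2$, the diagonal terms cancel and $U_{n,K}$ is a degenerate U-statistic of order two. It has an $L^2$-limit $U_n$ as $K\to\infty$, whose kernel is built from the Green function of $\T$, and
\begin{equation}\label{eqn:Utail}
\E(U_n-U_{n,K})^2\leq 2\sum_{|k|>K}|k|^{-4}.
\end{equation}
Let $y$ be the solution of
\begin{equation}\label{eqn:ODE}
4x\,y'=x(p-1-y^2)-2y(y^2-1),\qquad y(0)=1,
\end{equation}
that is analytic at zero, and define
$$\kappa_p=2\lim_{x\to\infty}x^{p/2-1}\exp\Big(-\int_0^x\frac{y(u)^2-1}{2u}\,\dint u\Big).$$
The proof of Lemma \ref{lem:f} shows that $0<\kappa_p<\infty$. For instance, $\kappa_2=2$.

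\begin{theorem}\label{thm:main}
Let $p>1$. In both the one-sample and the two-sample case there are constants $C,c>0$ depending only on $p$ such that, for $n\geq2$,
\begin{equation}\label{eqn:main}
\E\left(\frac{\log n}{2\pi p}\Big(\frac{C_{n,p}}{\E C_{n,p}}-1\Big)-U_n\right)^2\leq C(\log n)^{-c}.
\end{equation}
Moreover, for every $\varepsilon>0$,
\begin{equation}\label{eqn:mean}
\E C_{n,p}=\kappa_p\Big(\frac{\log n}{8\pi m}\Big)^{p/2}\Big(1+O\big((\log n)^{-1+\varepsilon}\big)\Big).
\end{equation}
\end{theorem}

The point of \eqref{eqn:main} is that $U_n$ does not depend on $p$. It follows that $\V C_{n,p}$ is of order $n^{-p}(\log n)^{p-2}$, that the limit law is one and the same weighted sum of centred chi-square variables for all $p$, and that the costs for different powers are asymptotically perfectly correlated. The one-sample limit theorem for $p=2$ is that of \cite{FM}. We claim no novelty for the leading order in \eqref{eqn:mean}, for which we refer to \cite{AST,AGGT}, although it is derived here from scratch. The endpoint $p=1$ is not covered.

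Averaging out $s$ logarithmic scales turns the cost $|w|^p$ into an effective cost $f_s(w)$, which solves a parabolic Monge-Amp\`ere equation. At the largest scale, the rescaled mean displacement is of order one, while $f_s$ varies over distances of order $\sqrt{\log n}$. So only its Hessian at the origin should matter, which explains the universality. The difficulty is that our error in approximating the cost in this way exceeds the fluctuations. We therefore compute the derivative of the cost with respect to a sample point. For this we compare two approximate solutions whose data differ by an amount that is large enough to dominate the approximation error and small enough for the response to be linear.

Several ingredients have predecessors. The reduction to low-frequency Hoeffding components by integration by parts follows the plan of \cite{FM}. Building approximate solutions from stochastic differential equations in the scale parameter is an idea from the scale-by-scale homogenization of \cite{CMOW,MOW}; see also \cite{ABK}. Testing against a corrected vector field goes back to Murat and Tartar \cite{MT}.

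Section \ref{sec:Preliminaries} introduces the effective cost and couples the sample with a white noise. In Section \ref{sec:Proof}, Theorem \ref{thm:main} is deduced from a linear response estimate, Theorem \ref{thm:response}. Section \ref{sec:Applications} contains the limit law and the variance asymptotics, and Theorem \ref{thm:response} is proven in Section \ref{sec:Response}.

Throughout, $n$ is large, $t=\log n$, $T=t/2$, and $\|\cdot\|_q$ is the norm in $L^q(\P)$. Integrals without a domain are Lebesgue integrals over $\T$. The letters $C,c$ denote positive constants independent of $n$, which depend only on $p$ when they occur in an exponent. The symbols $\lesssim$ and $\asymp$ hide such constants. For a random variable $Y$ and a positive, possibly random, $Y'$ we write
$$Y\prec Y'\quad\text{ if }\quad\|Y/Y'\|_q\leq C_{q,\varepsilon}\,t^{\varepsilon}\ \text{ for all }q\geq 1,\ \varepsilon>0.$$
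For random fields this is meant pointwise, with uniform constants. The relation $\prec$ is transitive and is preserved by products and by sums of $O(\log t)$ terms. We use a parameter $N$ that is taken sufficiently large in terms of $p$. We call $Y$ \textbf{negligible} if $Y\prec t^{C-cN}$, and $Y\approx Y'$ means that $Y-Y'$ is negligible. Finally, $w^\perp=(-w_2,w_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$.

\section{Preliminaries}\label{sec:Preliminaries}

\paragraph{The effective cost.} Let $f_0(w)=|w|^p$ and $r_s(w)=(s+|w|^2)^{1/2}$ for $w\in\R^2$. The index $s$ is dropped when its value is clear.

\begin{lemma}\label{lem:f}
There is a smooth function $f_s(w)$ of $s>0$ and $w\in\R^2$, radial in $w$, such that, with $r=r_s(w)$,
\begin{gather}
\partial_sf=\frac1{4\pi}\sqrt{\det\nabla^2f},\label{eqn:HJB}\\
\nabla^2f\asymp r^{p-2}\Id,\qquad |\nabla^lf|\leq C_l\,r^{p-l}\quad(l\geq0),\label{eqn:fbounds}\\
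|f_s-f_0|+r\,|\nabla f_s-\nabla f_0|\lesssim s\,r^{p-2}.\label{eqn:f0}
\end{gather}
Moreover, $f_s(0)=\kappa_p(s/4\pi)^{p/2}$ and $\nabla^2f_s(0)=2\pi p\,s^{-1}f_s(0)\Id$.
\end{lemma}

\begin{bew}
Equation \eqref{eqn:ODE} reads $xy'=h(x,y)$ with a polynomial $h$ such that $h(0,1)=0$ and $\partial_yh(0,1)=-1$. As $-1$ is not a positive integer, the theorem of Briot and Bouquet (see \cite[Section 11.1]{Hille}) gives a unique solution analytic near zero. It has $y'(0)=(p-2)/8$. Put $y_\infty=\sqrt{p-1}$. If $p=2$, then $y\equiv1$. Otherwise $y$ enters the open interval between $1$ and $y_\infty$, and at both endpoints the vector field points inwards. So $y$ exists and stays in this interval for all $x>0$.

From $(y-y_\infty)'=-\frac14(y+y_\infty)(y-y_\infty)+O(1/x)$ we get $y-y_\infty=O(1/x)$ as $x\to\infty$. Dividing \eqref{eqn:ODE} by $4x$ and differentiating $l\geq1$ times gives, by induction,
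$$(y^{(l)})'=-\big(y/2+O(1/x)\big)\,y^{(l)}+O(x^{-l-1}),\quad\text{ hence }\quad y^{(l)}=O(x^{-l-1}).$$
In particular, the limit defining $\kappa_p$ exists and is positive. Let $A$ solve $2xA'=(y^2-1)A$ with $A(0)=p\kappa_p/2$. Then $A$ is smooth and positive on $[0,\infty)$, $A(x)=px^{p/2-1}(1+O(1/x))$, and $A^{(l)}(x)=O(x^{p/2-1-l})$. By \eqref{eqn:ODE}, the function $\Lambda=A\cdot(2y+x)/p$ satisfies $\Lambda'=A/2$. Hence the Hessian of $w\mapsto\Lambda(|w|^2)$ has the eigenvalues $A$ and $Ay^2$, and $\frac p2\Lambda-x\Lambda'=Ay$. All assertions now follow for $f_s(w)=(s/4\pi)^{p/2}\Lambda(4\pi|w|^2/s)$.
\end{bew}

The scale of the fluctuations will be the number $a$ defined by $\nabla^2f_T(0)=a\Id$, that is,
\begin{equation}\label{eqn:a}
a=4\pi p\,f_T(0)/t\asymp t^{p/2-1}.
\end{equation}
Fix $s\geq1$, let $f^*$ be the Legendre transform of $f=f_s$, and put
$$\Phi(r,\delta)=(r+\delta)^{p-2}\delta^2,\qquad b(w,w')=\Phi(r(w),|w-w'|).$$
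Since $p>1$, the function $\Phi(r,\delta)/\delta$ increases in $\delta$, and integrating \eqref{eqn:fbounds} along segments gives
\begin{equation}\label{eqn:b}
\begin{split}
b(w,w')&\asymp(\nabla f(w')-\nabla f(w))\cdot(w'-w)\asymp|\nabla f(w')-\nabla f(w)|\,|w'-w|\\
&\asymp f(w)+f^*(\nabla f(w'))-\nabla f(w')\cdot w.
\end{split}
\end{equation}
Consequently $b(w,w')\asymp b(w',w)$, $b(w,w'')\lesssim b(w,w')+b(w',w'')$, and $|w|\lesssim\sqrt s+|\nabla f(w)|^{1/(p-1)}$. For $\Gamma\geq1$ we also have
\begin{equation}\label{eqn:dualerror}
|\nabla f(w')-\nabla f(w)|\leq\Gamma\,r(w)^{p-2}\quad\Longrightarrow\quad b(w,w')\lesssim\Gamma^C\,r(w)^{p-2},
\end{equation}
because the hypothesis and $r(w)\geq1$ force $|w-w'|\lesssim\Gamma+\Gamma^{1/(p-1)}$. Finally, for every $\varepsilon>0$,
\begin{equation}\label{eqn:absorb}
|f(z)-f_0(z)|\lesssim s\,r(z)^{p-2}\leq\varepsilon\,b(w,z)+C_\varepsilon\,s\,r(w)^{p-2}.
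\end{equation}
Indeed, let $\bar r=\max(r(z),r(w))$. If $|z-w|\leq r(w)/2$ or $\bar r\leq C'_\varepsilon\sqrt s$, then $r(z)$ and $r(w)$ are comparable. Otherwise $b(w,z)\asymp\bar r^{\,p}$, while $s\,r(z)^{p-2}\leq(\sqrt s/\bar r)^{\min(p,2)}\bar r^{\,p}$.

\paragraph{White noise.} Let $B_k$, $k\in2\pi\Z^2\setminus\{0\}$, be complex Brownian motions with $\E|B_k(u)|^2=u$, independent except for $B_{-k}=\overline{B_k}$, and let $(\mathcal F_u)$ be their filtration. With $\A=\{\omega\in\R^2:1\leq|\omega|\leq e\}$ we set
$$Z_u(x)=\sum_k\frac{e^{ik\cdot x}}{|k|^2}\int_0^u\1(ke^{-u'}\in\A)\,\dint B_k(u').$$
The mode $k$ is built up during $\log|k|-1\leq u\leq\log|k|$, so $\xi=-\Delta Z_\infty$ is a white noise on $\T$ without constant mode. We work between the times
$$u_0=N\log t\quad\text{ and }\quad u_1=T-2N\log t.$$
We divide $\T$ into dyadic squares, called \textbf{cells}, of side $\ell$ with $t^{2N}\leq n\ell^2\leq4t^{2N}$, and we write $P$ for averaging over cells. Note that $\ell e^{u_1}\asymp t^{-N}$. Let $S$ be a uniformly chosen subset of $\{1,\hdots,n\}$ of size $n'=n-\lceil nt^{-N}\rceil$, independent of the samples.

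\begin{lemma}\label{lem:coupling}
The family $B=(B_k)$ can be constructed from the cell counts of $(X_i)_{i\in S}$, the second sample (if any), and independent auxiliary variables in such a way that $P(\xi_n-\xi)=\Div E$ for a vector field $E\prec t^{1-N/2}$.
\end{lemma}

\begin{bew}
We use the dyadic scheme of \cite{KMT}. Bisect $[0,1)^2$ alternately in the two directions until the cells are reached. Let $M_I$ be the number of points $X_i$, $i\in S$, in a rectangle $I$ of the scheme, and let $D_I$ be the difference of the counts in its halves. Given the counts up to the level of $I$, the $D_I$ of this level are independent sums of $M_I$ fair signs. Their randomized quantile transforms $G_I$ are independent standard Gaussian variables, and $|D_I-\sqrt{M_I}\,G_I|\leq C(1+G_I^2)$ by Tusn\'ady's inequality (see \cite{BM}). Since $\|\sqrt{M_I}-\sqrt{n'|I|}\|_q\leq C_q$, we get $\|D_I/\sqrt{n'|I|}-G_I\|_q\leq C_qt^{-N}$. By Rosenthal's inequality for the omitted points, the Haar coefficient of $\sqrt n(\mu_n-1)$ at $I$ differs from $G_I$ by $O(t^{-N/2})$ in every $L^q$.

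Complete the $G_I$ by independent variables to the Haar coefficients of a white noise $\xi^X$. In the one-sample case let $\xi=-\xi^X$. In the two-sample case construct $\xi^Y$ likewise and let $\xi=(\xi^Y-\xi^X)/\sqrt2$. Then draw $B$ from its conditional law given $\xi$. Each normalized Haar function is the divergence of a field bounded by one and supported in its rectangle. Summing over the $O(t)$ levels gives $E$.
\end{bew}

By Chernoff's bound, all cell counts of $(X_i)_{i\notin S}$ and of the full samples are within a factor $1\pm t^{-N/4}$ of their means, except on an event of probability at most $Cn\exp(-ct^{N/2})$. This decays faster than any power of $n$, while the quantities to be estimated have $L^q$-norms of at most $C_qn^C$. We shall therefore use these bounds on the counts without further comment.

\paragraph{Plans.} A \textbf{plan} is a probability measure on triples $(x,X,z)\in\T\times\T\times\R^2$ under which $X$ has law $\mu_n$, $X+z/\sqrt m$ has law $\nu_n$, and $x$ has density $P\mu_n$ and lies in the cell of $X$. Integration with respect to a plan is denoted by $\av{\cdot}$. The rescaled cost
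$$F=m^{p/2}C_{n,p}$$
is the minimum of $\av{f_0(z)}$ over all plans. We use the upper bound of \cite{AKT,TY}: for $q\geq1$, the empirical measure of $l\geq2$ uniform points in the unit square and the uniform measure satisfy
\begin{equation}\label{eqn:AKT}
\E W_q^q\leq C_q(\log l/l)^{q/2}.
\end{equation}
Since $W_p\leq W_q$ for $p\leq q$, this gives $F\prec t^{p/2}$. We call a smooth random field $G$ on $\T$ \textbf{tame} if $G\prec t^C$ and $\nabla G\prec t^Ce^{u_1}$. With $\theta=\frac12\min(p-1,1)$ we put
$$[G](x)=\sup_{x'\neq x}\frac{|G(x')-G(x)|}{(e^{u_1}\dist(x,x'))^\theta}.$$

\begin{lemma}\label{lem:sampling}
Let $G$ be tame and consider a plan with $\av{|z|^p}\prec t^C$.
\begin{itemize}
\item[a)] We have $[G]\prec t^C$, $\av{|G(X)|^q}^{1/q}\prec t^C$ for all $q\geq 1$, and $\av{|G(X)-G(x)|\,|z|^{p-1}}\approx0$.
\item[b)] Every field $H\prec t^C$ satisfies $\av{H(x)}\approx\int H$.
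\item[c)] If $\varphi$ is $\mathcal F_{u_1}$-measurable and $\nabla\varphi$ is tame, then
$$\av{\nabla\varphi(x)\cdot z}\approx\xi_n(\varphi)\approx\int\nabla\varphi\cdot\nabla Z_{u_1}.$$
\end{itemize}
\end{lemma}

\begin{bew}
Part b) holds because $P\mu_n=1+O(t^{-N/4})$. By Morrey's inequality, the supremum and the rescaled $\theta$-H\"older seminorm of $G$ on a ball of radius $e^{-u_1}$ are $\prec t^C$. On a ball that is $2^l$ times larger, the $L^q$-norm of the supremum grows by a factor $O(4^{l/q})$. Summing over $l$ with $q>2/\theta$ gives $[G]\prec t^C$. On the segment from $X$ to $X+z/\sqrt m$, the field $G$ differs from $G(x)$ by at most
$$C\,[G](x)\,t^{-N\theta}(1+|z|)^\theta.$$
Since $\theta+\max(1,p-1)<p$, H\"older's inequality yields a). As $\xi_n(\varphi)=\sqrt m\av{\varphi(X+z/\sqrt m)-\varphi(X)}$, it also yields the first relation in c).

By Lemma \ref{lem:coupling},
$$\xi_n(\varphi)-\xi(\varphi)=-\int\nabla\varphi\cdot E+\big((1-P)(\xi_n-\xi)\big)(\varphi).$$
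The $k$-th Fourier coefficient of $(1-P)(\xi_n-\xi)$ has $L^q$-norm at most $C_q\min(1,\ell|k|)$, so its $H^{-2}$-norm is $\prec\ell\sqrt t$. Because $\nabla^2\varphi\prec t^Ce^{u_1}$, both terms are negligible. Finally, given $\mathcal F_{u_1}$, the difference $\xi(\varphi)-\int\nabla\varphi\cdot\nabla Z_{u_1}$ is centred Gaussian with variance at most $e^{-2u_1}\int|\nabla\varphi|^2$.
\end{bew}

\section{Proof of Theorem \ref{thm:main}}\label{sec:Proof}

The next theorem, proven in Section \ref{sec:Response}, says that the force $\nabla f_0(z)$ of an optimal plan responds linearly to the low modes of the sample.

\begin{theorem}\label{thm:response}
Let $N$ be sufficiently large and let $\av{\cdot}$ be an optimal plan.
\begin{itemize}
\item[a)] We have $F-f_T(0)\prec a$.
\item[b)] Let $|k|\leq t^{N-1}$ and $\eta=\nabla g_k/|k|$. There is a tame $\mathcal F_{u_1}$-measurable vector field $V$ with $\Div(V-\eta)=0$ such that
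$$\big\|\av{V(X)\cdot\nabla f_0(z)}-a\,\xi_n(g_k)/|k|\big\|_2\leq Ca\,t^{-c}.$$
All bounds are uniform in $k$.
\end{itemize}
\end{theorem}

We first show that only low modes matter. Functions of the sample points can be expanded in the orthonormal basis of products whose factors are $1$ or some $g_k$. Let $\Pi$ be the orthogonal projection onto the products with at most $K$ non-constant factors, each with $|k|\leq K$.

\begin{lemma}\label{lem:low}
There is an $N_0=N_0(p)\geq1$ such that $\|F-\Pi F\|_2\leq C/t$ for $K=t^{N_0}$.
\end{lemma}

\begin{bew}
Let $F^{i,w}$ be obtained from $F$ by shifting $X_i$ by $w\in[-1,1]^2$. We claim that
\begin{equation}\label{eqn:shift}
\sum_{i=1}^n\E(F^{i,w}-F)^2\lesssim t^C(|w|^c+n^{-c}).
\end{equation}
In Fourier variables, the left-hand side is the quadratic form with multiplier $\sum_l|e^{ik_l\cdot w}-1|^2$. The average of this multiplier over $w\in[0,1]^2$ is twice the number of non-zero $k_l$. Its average over $w\in[0,1/K]^2$ is at least a constant if some $|k_l|>K$. Together with the same bound for the second sample, \eqref{eqn:shift} thus gives $\|F-\Pi F\|_2^2\lesssim t^C(K^{-1}+K^{-c}+n^{-c})$, which proves the lemma.

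By Kantorovich duality, $F=\int\varphi_1\,\dint\mu_n+\int\varphi_2\,\dint\nu_n$ for continuous functions with
$$\varphi_1(x)=\min_{x'}\big(m^{p/2}\dist(x,x')^p-\varphi_2(x')\big),$$
where for $x=X_i$ the minimum is attained at the partners of $X_i$ in an optimal plan. Then $F-F^{i,w}\leq(\varphi_1(X_i)-\varphi_1(X_i+w))/n$. Moreover, $\E(F^{i,w}-F)_+^2=\E(F-F^{i,-w})_+^2$. So it suffices to bound the expectation of
\begin{equation}\label{eqn:shift2}
\frac1n\sum_{i=1}^n(\varphi(X_i+w)-\varphi(X_i))^2,\qquad\varphi=\varphi_1/\sqrt m.
\end{equation}

Divide $\T$ into equal squares $I$ of side $\asymp t/\sqrt n$. Outside an event whose probability decays faster than any power of $n$, each contains between $1$ and $Ct^2$ of the $X_i$. We use a standard monotonicity argument (compare \cite{DMT}). Let $x'$ be a minimizer for $x$, let $L=\sqrt m\dist(x,x')$, and let $\tau=C't$ with $C'$ large. Suppose that $L\geq4\tau$. The ball of radius $\tau/\sqrt m$ centred at distance $2\tau/\sqrt m$ from $x$ in the direction of $x'$ contains some $X_i$. For every displacement $z$ of $X_i$ in the optimal plan, exchanging the two minimizers gives
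$$L^p+|z|^p\leq(L-\tau)^p+(|z|+3\tau)^p.$$
Hence $(3L/4)^{p-1}\leq3(|z|+3\tau)^{p-1}$, so that $L\lesssim|z|+t$. If $L_I$ is the largest value of $L$ for $x\in I$, it follows that
$$\sum_I|I|\,L_I^p\lesssim t^p+t^2F\prec t^C.$$

On $I$ we have $|\nabla\varphi|\leq pL_I^{p-1}$. Thus the norm of $\nabla\varphi$ in $L^{p/(p-1)}(\T)$ is $\prec t^C$. In two dimensions $W^{1,p/(p-1)}$ embeds into $H^{c}$ for some $c>0$, so $\int(\varphi(\cdot+w)-\varphi)^2\prec t^C|w|^{2c}$. Up to a constant, \eqref{eqn:shift2} is bounded by this integral plus $t^2n^{-1}\sum_I|I|L_I^{2p-2}$. Since $\max_IL_I^p\prec t^Cn$, the last term is $\prec t^Cn^{-\min(1,2/p)}$. This proves \eqref{eqn:shift}.
\end{bew}

\paragraph{Proof of Theorem \ref{thm:main}:} Formula \eqref{eqn:mean} follows from Theorem \ref{thm:response} a), Lemma \ref{lem:f}, and \eqref{eqn:a}. Take $K=t^{N_0}$ and $N\geq N_0+1$, and put $H=F-\frac a2U_{n,K}$.

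Let $R_i$ be the conditional mean of $\nabla f_0(z)$ given $X=X_i$ under an optimal plan. Moving $X_i$ while keeping its partners gives a $C^1$ upper bound for the Lipschitz function $F$, with equality at the actual position. Hence $\nabla_{X_i}F=-\sqrt m\,R_i/n$ almost surely. For $|k|\leq K$ let $H_k$ be the integral of $H\,g_k(X_1)$ over $X_1$, which is a function of the remaining points. If $\Psi$ is another such function, integration by parts shows that
\begin{equation}\label{eqn:Hk}
\E[\Psi H_k]=-\frac{\sqrt m}{n|k|}\,\E\big[\Psi\,\big(\eta(X_1)\cdot R_1-a\,\xi_n(g_k)/|k|\big)\big].
\end{equation}
Suppose that $\Pi H_k\neq0$ and choose $\Psi=\Pi H_k/\|\Pi H_k\|_2$. We show that the expectation on the right-hand side is $O(at^{-c})$.

The function $\Psi$ is symmetric in $X_2,\hdots,X_n$, and its expansion has at most $K$ non-constant factors per term. So resampling one of these points changes it by at most $\sqrt{2K/(n-1)}$ in $L^2$. Its symmetrization $\overline\Psi$ over $X_1,\hdots,X_n$ therefore satisfies $\|\Psi-\overline\Psi\|_2\leq\sqrt{2K/(n-1)}$ and $\|\overline\Psi\|_2\leq1$.

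Let $G$ be a tame field that is a function of $B$. The points $X_i$ remain exchangeable given $B$ and the second sample. For $1<q<\min(2,p/(p-1))$, Lemma \ref{lem:sampling} a) and H\"older's inequality give $\frac1n\sum_i|G(X_i)|^q|R_i|^q\prec t^C$. Comparing the $\ell^2$-norm with the $\ell^q$-norm, we obtain $\E|G(X_1)|^2|R_1|^2\lesssim t^Cn^{2/q-1}$. Consequently,
\begin{equation}\label{eqn:sym}
\begin{split}
\E[\Psi\,G(X_1)\cdot R_1]&=\E\big[\overline\Psi\av{G(X)\cdot\nabla f_0(z)}\big]+O(n^{-c}),\\
\E\big[|\Psi|\,|G(X_1)|\,|R_1|\big]&\lesssim t^C.
\end{split}
\end{equation}

Let $V$ be as in Theorem \ref{thm:response} and $\Upsilon=\Psi\,(V-\eta)(X_1)\cdot R_1$. Conditionally on $1\notin S$, the point $X_1$ is uniform and independent of $B$ and the other points. As a function of $X_1$, $R_1$ is a gradient, whereas $V-\eta$ is divergence-free. Thus $\E[\Upsilon\mid1\notin S]=0$. Given the samples, $B$, and the cell counts of $(X_i)_{i\in S}$, the probability of $1\notin S$ is the fraction of omitted points in the cell of $X_1$. This equals $(1+O(t^{-N/4}))\,\P(1\notin S)$. By the second line of \eqref{eqn:sym}, $\E\Upsilon$ is negligible.

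We may therefore replace $\eta$ by $V$ in \eqref{eqn:Hk}. The first line of \eqref{eqn:sym} and Theorem \ref{thm:response} b) now give
$$\|\Pi H_k\|_2\lesssim\frac{a\,t^{-c}}{\sqrt n\,|k|}.$$
By symmetry the same holds for every point of either sample. Each non-constant basis product has a non-constant factor, so
$$\V(\Pi H)\leq2n\sum_{|k|\leq K}\|\Pi H_k\|_2^2\lesssim a^2t^{-2c}\log t.$$
As $\Pi U_{n,K}=U_{n,K}$ and $a\gtrsim t^{-1/2}$, Lemma \ref{lem:low} and \eqref{eqn:Utail} yield $\|F-\E F-\frac a2U_n\|_2\lesssim at^{-c}$ with a smaller $c$. By \eqref{eqn:a} and \eqref{eqn:mean}, $a/2=2\pi p\,t^{-1}\E F\,(1+O(t^{-1/2}))$, and \eqref{eqn:main} follows.\hfill $\Box$

\section{Applications of Theorem \ref{thm:main}}\label{sec:Applications}

\paragraph{The limit law in Kolmogorov distance.} The variables $\xi(g_k)$ are independent and standard Gaussian. We define
$$\chi=\sum_{k\in2\pi\Z^2\setminus\{0\}}\frac{\xi(g_k)^2-1}{|k|^2}.$$

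\begin{corol}
For every $p>1$ there are $C,c>0$ such that, in both cases and for $n\geq2$,
$$d_K\left(\frac{\log n}{2\pi p}\Big(\frac{C_{n,p}}{\E C_{n,p}}-1\Big),\chi\right)\leq C(\log n)^{-c}.$$
\end{corol}

\begin{bew}
The vector $(\xi_n(g_k))_{|k|\leq t}$ is a normalized sum of $n$ independent, identically distributed, centred vectors of dimension $l\asymp t^2$, with identity covariance and norm $O(\sqrt l)$. By Bentkus' theorem \cite{Bentkus}, its probabilities of convex sets differ from the Gaussian ones by $O(l^{7/4}n^{-1/2})$. The sublevel sets of $U_{n,t}$ are ellipsoids, so this bounds the Kolmogorov distance between $U_{n,t}$ and the corresponding partial sum of $\chi$. The partial sums have uniformly bounded densities, since each contains an independent exponential summand. The remaining errors are $O(t^{-c})$ in $L^2$ by \eqref{eqn:Utail}, its analogue for $\chi$, and \eqref{eqn:main}. Chebyshev's inequality completes the proof.
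\end{bew}

The third cumulant of $\chi$ is $8\sum_k|k|^{-6}>0$. Hence normal approximation of the planar matching cost fails for every $p>1$.

\paragraph{Variance and correlations.} Let $\mathsf G=\sum_{l\geq0}(-1)^l(2l+1)^{-2}$ be Catalan's constant. As $U_n$ is a degenerate U-statistic, its variance converges to $2\sum_k|k|^{-4}=\mathsf G/(12\pi^2)$ (see also \cite{FM}). Theorem \ref{thm:main} thus has the following consequence.

\begin{corol}
For every $p>1$,
$$\V C_{n,p}\sim\frac{p^2\,\mathsf G\,\kappa_p^2}{3}\,\frac{(\log n)^{p-2}}{(8\pi m)^p}\quad\text{ as }n\to\infty.$$
For all $p,q>1$, the correlation of $C_{n,p}$ and $C_{n,q}$, computed from the same points, tends to one.
\end{corol}

\section{Proof of Theorem \ref{thm:response}}\label{sec:Response}

In this section $u\in[u_0,u_1]$. At time $u$, the functions $f$, $f^*$, $r$, and $b$ are taken with the parameter $s=s_u=T-u\geq2N\log t$.

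\paragraph{Integration over scales.} For an adapted field $h(u,x,\omega)$, $\omega\in\A$, with $h(u,x,-\omega)=\overline{h(u,x,\omega)}$ we write
$$h\,\dint W=e^{-u}\sum_{k:\,ke^{-u}\in\A}h(u,x,ke^{-u})\,e^{ik\cdot x}\,\dint B_k(u)$$
and call $h$ the \textbf{symbol}. For example, $\nabla Z$ has the symbol $i\omega/|\omega|^2$. At a fixed $x$, the covariation of $h\,\dint W$ and $h'\,\dint W$ per unit time is the Riemann sum
\begin{equation}\label{eqn:bracket}
e^{-2u}\sum_{k}(h\overline{h'})(ke^{-u})=\frac1{4\pi^2}\int_\A h\overline{h'}\,\dint\omega+O\big(e^{-u}\|h\overline{h'}\|_{C^1(\A)}\big).
\end{equation}
We call a field $Y\prec t^C$ an \textbf{almost martingale} if $\dint Y=h\,\dint W+e^{-u}h_0\,\dint u$ with $\|h\|_{C^2(\A)}+|h_0|\prec t^C$. Our vector-valued symbols are sums of symbols of three types:
\begin{itemize}
\item[(I)] $i\omega$ times a real even function of $\omega$;
\item[(II)] $i\omega^\perp$ times a real even function of $\omega$;
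\item[(III)] a real even vector-valued function of $\omega$.
\end{itemize}

\begin{lemma}\label{lem:average}
\begin{itemize}
\item[a)] If $Y$ is an almost martingale on $[u',u'']$, then $\int Y_{u''}\approx\int Y_{u'}$.
\item[b)] If the symbols of two vector-valued almost martingales have no type in common, their scalar product is an almost martingale.
\end{itemize}
\end{lemma}

\begin{bew}
By the embedding of $H^2(\A)$ into $L^\infty(\A)$ and Bessel's inequality, the quadratic variation of $\int Y_u$ per unit time is at most
$$Ce^{-2u}\sum_k\Big\|\int h(u,x,\cdot)\,e^{ik\cdot x}\,\dint x\Big\|^2_{H^2(\A)}\lesssim e^{-2u}\int\|h(u,x,\cdot)\|_{H^2(\A)}^2\,\dint x.$$
Since $e^{-u_0}=t^{-N}$, the Burkholder-Davis-Gundy inequality gives a). In b) the covariation vanishes. For types (I) and (II) this holds because $\omega\cdot\omega^\perp=0$, and for the other pairs the sum in \eqref{eqn:bracket} is over an odd function.
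\end{bew}

\paragraph{The approximate displacement.} For $M=\nabla^2f_s(w)$ we define $\alpha(s,w,\omega)$ and $\beta(s,w,\omega)$ by
$$\beta=\frac{|\omega|^2}{\omega\cdot M^{-1}\omega},\qquad\sigma:=\beta M^{-1}\omega=\omega+\alpha\,\omega^\perp.$$
Both are real and even in $\omega$. By \eqref{eqn:fbounds}, $|\nabla_w^l\alpha|\lesssim r^{-l}$ and $|\nabla_w^l\beta|\lesssim r^{p-2-l}$ for $l\geq0$, and likewise for their derivatives in $\omega$. The average of $\beta$ over the unit circle is $\sqrt{\det M}$. Differentiating this identity in $M$ shows that the average of $\sigma\otimes\sigma$ is $\frac12\sqrt{\det M}\,M^{-1}$.

Starting at a time $u'$, we solve for each $x\in\T$ the equations
\begin{equation}\label{eqn:SDE}
\dint J=\frac{i\sigma}{|\omega|^2}\,\dint W,\qquad\dint\psi=\frac{e^{-u}\alpha}{|\omega|^2}\,\dint W,\qquad\dint\phi=\frac{e^{-u}\beta}{|\omega|^2}\,\dint W,
\end{equation}
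with coefficients evaluated at $(s_u,J_u(x),\omega)$ and with $\psi_{u'}=\phi_{u'}=0$. We write $r=r(J)$ and $v=\nabla f(J)$. The initial field $J_{u'}$ is assumed to be smooth and $\mathcal F_{u'}$-measurable, with
\begin{equation}\label{eqn:initial}
J_{u'}\prec\sqrt t,\qquad r_{u'}^{p-2}\prec a,\qquad\nabla^lJ_{u'}\prec e^{lu'}\quad(l\geq1).
\end{equation}
Only finitely many Brownian motions are involved, and $\sigma$ is bounded with all its derivatives in $w$. So the solutions exist, are smooth in $x$, and may be differentiated under the stochastic integral (see \cite[Chapter 4]{Kunita}).

\begin{lemma}\label{lem:J}
The following statements hold for $u'\leq u\leq u_1$.
\begin{itemize}
\item[a)] We have $J\prec\sqrt t$, $\nabla^lJ\prec e^{lu}$ for $l\geq1$, and $\nabla^{l+1}\psi,\nabla^{l+1}\phi\prec t^Ce^{lu}$ for $l\geq0$.
\item[b)] The fields $f(J)$, $(\partial_sf)(J)$, and $v$ are almost martingales, and $v$ has a symbol of type (I).
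\item[c)] Every field $G\prec r^{p-2}$ satisfies $\int G\prec a$.
\item[d)] The residuals
$$e_1=\nabla Z_u-\nabla Z_{u'}+\nabla^\perp\psi-(J_u-J_{u'}),\qquad e_2=\nabla\phi-(v_u-v_{u'})$$
are almost martingales with symbols of type (III), and
$$e_1\prec1,\qquad e_2\prec(s_{u'}/s_u)^{(p-2)_+/2}\,r_u^{p-2}.$$
\end{itemize}
\end{lemma}

\begin{bew}
a) Since $\sigma$ is bounded,
\begin{equation}\label{eqn:increment}
J_u-J_{\bar u}\prec\sqrt{s_{\bar u}}\quad\text{ for }u'\leq\bar u\leq u.
\end{equation}
The field $Y=e^{-lu}\nabla^lJ$ satisfies $\dint Y=-lY\,\dint u+h\,\dint W$ with $|h|\lesssim s^{-1/2}|Y|+Y'$, where $Y'$ is a polynomial in the norms of the rescaled derivatives of orders $1,\hdots,l-1$. As $s\geq\log t$, It\^o's formula gives
$$\frac{\dint}{\dint u}\E|Y|^q\leq-\E|Y|^q+C_q\,\E|Y'|^q$$
for $q\geq2$ and $n$ large in terms of $q$ and $l$. So $Y\prec1$ by induction on $l$. The bounds for $\psi$ and $\phi$ follow by differentiating \eqref{eqn:SDE} and applying the Burkholder-Davis-Gundy inequality.

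b) By \eqref{eqn:bracket}, the covariance matrix of $J$ per unit time is
\begin{equation}\label{eqn:Sigma}
\Sigma=\frac1{4\pi}\sqrt{\det M}\,M^{-1}+O(e^{-u})\asymp\Id.
\end{equation}
By \eqref{eqn:HJB} and its derivatives, $f$, $\partial_sf$, and the components of $\nabla f$ all solve $\partial_sg=\frac1{8\pi}\sqrt{\det M}\operatorname{tr}(M^{-1}\nabla^2g)$. Hence the drift of $g(s_u,J_u)$ is $O(e^{-u}|\nabla^2g|)$. The symbol of $v$ is $iM\sigma/|\omega|^2=i\beta\omega/|\omega|^2$.

c) Since $\partial_sf\asymp r^{p-2}$, part b), Lemma \ref{lem:average} a), and \eqref{eqn:initial} give $\int r^{p-2}\prec a$. For $\varepsilon>0$ and each $x$, the event $|G(x)|>t^\varepsilon r(x)^{p-2}$ has probability smaller than any power of $t$. As $G\prec t^C$, its contribution to $\int G$ is smaller than any power of $t$ in every $L^q$.

d) The symbols of $e_1$ and $e_2$ arise when the spatial derivative falls on $\alpha(s,J(x),\omega)$ or $\beta(s,J(x),\omega)$. They are real and even, and by a) they are $\prec r^{-1}$ and $\prec r^{p-3}$, respectively. Since $r^2\geq s$ and $\int_{u_0}^{u_1}\dint u/s_u\leq\log t$, we get $e_1\prec1$.

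The drift of $e_2$ is negligible. Cut $[u',u]$ into $O(\log t)$ intervals on each of which $s$ varies by a factor of at most two. On such an interval with left endpoint $\bar u$, \eqref{eqn:increment} shows that $r\prec r_{\bar u}\prec r$. So the symbol of $e_2$ is $\prec s_{\bar u}^{-1/2}r_{\bar u}^{p-2}$ there. As $r_{\bar u}$ is $\mathcal F_{\bar u}$-measurable, the stochastic integral over the interval is $\prec r_{\bar u}^{p-2}$. Again by \eqref{eqn:increment}, $r_u\prec r_{\bar u}\prec(s_{u'}/s_u)^{1/2}r_u$. We use the first of these bounds if $p\leq2$ and the second if $p>2$.
\end{bew}

Let $k$ and $\eta$ be as in Theorem \ref{thm:response}, and let $0\leq\lambda\leq t^{1/8}$. We put $\zeta_u=\nabla Z_u+\lambda\eta$ and solve \eqref{eqn:SDE} from time $u_0$ with $J_{u_0}=\zeta_{u_0}$, which satisfies \eqref{eqn:initial}. The field
$$j=\zeta+\nabla^\perp\psi$$
has the same divergence as $\zeta$, and $j-J=e_1\prec1$. We show that $j$ nearly minimizes $\int f(j)$ among such fields by means of the dual functional
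$$\mathcal I_u(\varphi)=\int\big(\nabla\varphi\cdot\zeta_u-f_{s_u}^*(\nabla\varphi)\big).$$

\begin{lemma}\label{lem:dual}
For every $\varepsilon>0$ there is an $\mathcal F_{u_1}$-measurable $\varphi$ with tame gradient such that, at time $u_1$ and with $\widetilde J=(\nabla f)^{-1}(\nabla\varphi)$,
$$\int\big(b(J,j)+b(J,\widetilde J)\big)\prec t^\varepsilon a\quad\text{ and }\quad\mathcal I_{u_1}(\varphi)-\int f_{s_{u_0}}(\zeta_{u_0})\prec t^\varepsilon a.$$
\end{lemma}

\begin{bew}
Write $\mathcal I^*=\int f_{s_{u_0}}(\zeta_{u_0})$. By Lemma \ref{lem:J} c) and d), $\int b(J,j)\prec a$. We have $f(j)=f(J)+v\cdot(j-J)+O(b(J,j))$, and the first two terms are almost martingales. Hence $\int f(j)-\mathcal I^*\prec a$ at time $u_1$. For every $\varphi$ we have $\int\nabla\varphi\cdot j=\int\nabla\varphi\cdot\zeta$, so that by \eqref{eqn:b}
$$\int f(j)-\mathcal I_{u_1}(\varphi)\asymp\int b(j,\widetilde J)\geq0.$$
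It therefore suffices to find $\varphi$ with $(\mathcal I^*-\mathcal I_{u_1}(\varphi))_+\prec t^\varepsilon a$.

We build $\varphi$ on finitely many time blocks. If $p\leq2$, the only block is $[u_0,u_1]$. If $p>2$, we fix an integer $L\geq p$ and cut $[u_0,u_1]$ at the times where $s=t^{l/L}$, $1\leq l<L$. We start with $\varphi=a(Z_{u_0}+\lambda g_k/|k|)$. By Taylor's formula $\nabla f(\zeta_{u_0})-a\zeta_{u_0}\prec at^{-1/4}$, so \eqref{eqn:b} and \eqref{eqn:dualerror} give $\mathcal I^*-\mathcal I_{u_0}(\varphi)\prec a$.

Consider a block $[\bar u,u'']$, and suppose that the current $\varphi$ is $\mathcal F_{\bar u}$-measurable with
\begin{equation}\label{eqn:induction}
\nabla\varphi\prec t^{(p-1)/2},\qquad\nabla^{l+1}\varphi\prec t^Ce^{l\bar u}\quad(l\geq1).
\end{equation}
This is true for the first block. We leave $\varphi$ unchanged until $u'=\bar u+N\log t$. During this pause, $w=(\nabla f_s)^{-1}(\nabla\varphi)$ satisfies $w\prec\sqrt t$ and $r_s(w)^{p-2}\prec a$, where for $p\leq2$ we use that $s\asymp t$. Since $\partial_sf_s^*(\nabla\varphi)=-(\partial_sf_s)(w)$, Lemma \ref{lem:average} a) gives $\mathcal I_{\bar u}(\varphi)-\mathcal I_{u'}(\varphi)\prec a$.

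Now we start a fresh solution $(\widehat J,\widehat\phi)$ of \eqref{eqn:SDE} from $\widehat J_{u'}=(\nabla f)^{-1}(\nabla\varphi)$. Differentiating $\nabla f(\widehat J_{u'})=\nabla\varphi$ repeatedly gives $\nabla^l\widehat J_{u'}\prec(t^Ce^{\bar u})^l$. So, thanks to the pause, \eqref{eqn:initial} holds for large $N$. Put $\varphi_u=\varphi+\widehat\phi_u$. The symbol of $\nabla\varphi_u$ has types (I) and (III), and that of $\zeta-\widehat J$ has type (II). Thus
$$Y=f(\widehat J)+\nabla\varphi_u\cdot(\zeta-\widehat J)$$
is an almost martingale, and $\int Y_{u''}\approx\int Y_{u'}=\mathcal I_{u'}(\varphi)$. By \eqref{eqn:b},
$$\int Y_{u''}-\mathcal I_{u''}(\varphi_{u''})\asymp\int b\big(\widehat J_{u''},(\nabla f)^{-1}(\nabla\varphi_{u''})\big).$$
By Lemma \ref{lem:J} d), $\nabla\varphi_{u''}-\nabla f(\widehat J_{u''})\prec t^{(p-2)_+/(2L)}\,r(\widehat J_{u''})^{p-2}$. Hence \eqref{eqn:dualerror} and Lemma \ref{lem:J} c) show that the last integral is $\prec t^{C/L}a$. The same residual bound and Lemma \ref{lem:J} a) give \eqref{eqn:induction} for $\varphi_{u''}$ at time $u''$.

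After the last block, $\nabla\varphi$ is tame and the total loss is $\prec t^{C/L}a$, or $\prec a$ if $p\leq2$. It remains to take $L$ large.
\end{bew}

\paragraph{Comparison with an optimal plan.} Inside $\av{\cdot}$, fields without an argument are evaluated at time $u_1$ and at the point $x$.

\begin{lemma}\label{lem:compare}
For $\lambda=0$, every optimal plan satisfies $\av{b(J,z)}\prec a$. Moreover, $F-f_T(0)\prec a$.
\end{lemma}

\begin{bew}
Fix $\varepsilon>0$. We first construct some plan with $\av{b(J,z)}\prec t^\varepsilon a$. By Lemma \ref{lem:coupling}, the field
$$Q=\nabla(-\Delta)^{-1}P\xi-E+\nabla^\perp\psi$$
satisfies $-\Div Q=P\xi_n$. We claim that $Q-J\prec1$. As $j-J\prec1$, it suffices to bound the variance of the Gaussian vector $\nabla(-\Delta)^{-1}P\xi(x)-\nabla Z_{u_1}(x)$.

Let $\Gamma_x$ be the kernel of $\nabla(-\Delta)^{-1}$ at $x$, and let $\Gamma_x^\ell$ be its smooth mollification at scale $\ell$. Both $P\Gamma_x$ and $\Gamma^\ell_x$ are $O(1/\ell)$ within distance $4\ell$ of $x$, and at a distance $d>4\ell$ they differ by $O(\ell/d^2)$. So they differ by $O(1)$ in $L^2(\T)$. In Fourier variables, the variance of $\xi(\Gamma_x^\ell)-\nabla Z_{u_1}(x)$ is $O(1+\log(e^{-u_1}/\ell))=O(\log t)$. This proves the claim.

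The densities $\varrho_\tau=(1-\tau)P\mu_n+\tau P\nu_n=1+O(t^{-N/4})$, $0\leq\tau\leq1$, solve the continuity equation with the square integrable velocity $Q/(\sqrt m\,\varrho_\tau)$. By the superposition principle \cite[Theorem 8.2.1]{AGS}, there is a probability measure on integral curves $(x_\tau)$ of this velocity under which $x_\tau$ has density $\varrho_\tau$. The rescaled displacement of such a curve differs from $J(x_0)$ by
$$\int_0^1(Q/\varrho_\tau-J)(x_\tau)\,\dint\tau+\int_0^1\big(J(x_\tau)-J(x_0)\big)\,\dint\tau.$$
Fix a large $q$. With respect to the measure on curves, the $L^q$-norm of the first term is $\prec1$. That of the second is negligible, because $[J]\prec t^C$, $Q\prec\sqrt t$, and $e^{u_1}/\sqrt m\asymp t^{-2N}$.

Within each cell, join $x=x_0$ to $\mu_n$ and $x_1$ to $\nu_n$ by couplings that are optimal for $W_q$. Given the counts, the points of a cell are uniform, and there are $\asymp t^{2N}$ of them. By \eqref{eqn:AKT}, these couplings add a rescaled displacement whose $L^q$-norm is $\prec1$. We obtain a plan with $\av{|z-J|^q}\prec1$. Now $b(J,z)\lesssim r^{p-2}(1+|z-J|)^{p+2}$ and $\av{r^{p-2}}\prec a$. Splitting according to whether $(1+|z-J|)^{p+2}\leq t^\varepsilon$ gives $\av{b(J,z)}\prec t^\varepsilon a$ if $q$ is large enough.

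Let $\varphi$ be as in Lemma \ref{lem:dual}. For this plan and for any optimal one, Lemma \ref{lem:sampling} b) and c) yield
$$\av{f_0(z)}\approx\mathcal I_{u_1}(\varphi)+\av{f(z)+f^*(\nabla\varphi)-\nabla\varphi\cdot z}+\av{f_0(z)-f(z)}.$$
The middle term is comparable to $\langle b(z,\widetilde J)\rangle$. By \eqref{eqn:absorb} with $w=J$, Lemma \ref{lem:dual}, and $s_{u_1}\prec1$, we get
$$c\av{b(J,z)}-\mathcal R\leq\av{f_0(z)}-\mathcal I_{u_1}(\varphi)\leq C\av{b(J,z)}+\mathcal R$$
with $\mathcal R\prec t^\varepsilon a$. Apply the upper bound to the constructed plan and the lower bound to an optimal one. This shows that $F-\mathcal I_{u_1}(\varphi)\prec t^\varepsilon a$ and that the optimal plan has $\av{b(J,z)}\prec t^\varepsilon a$. Finally, $\int f_{s_{u_0}}(\nabla Z_{u_0})-f_T(0)\prec a$, since $u_0\prec1$ and $\nabla Z_{u_0}\prec1$. As $\varepsilon$ was arbitrary, both assertions follow.
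\end{bew}

\paragraph{The response to a perturbation.} From now on, fields without a prime belong to $\lambda=0$ and fields with a prime to some $\lambda\in[1,t^{1/8}]$. The next lemma shows that little of the energy of $D=J'-J$ lies where the linearization of $\nabla f$ around $J$ fails.

\begin{lemma}\label{lem:stable}
There is a $\gamma=\gamma(p)\in(0,1/2]$ such that, at time $u_1$,
$$\Big\|\int b(J,J')\min(1,|D|/r)\Big\|_2\lesssim\lambda^2a\,t^{-\gamma/10}.$$
\end{lemma}

\begin{bew}
The symbols of $v'-v$ and $D$ have types (I) and (II). So $\mathcal E=(v'-v)\cdot D\asymp b(J,J')$ is an almost martingale. It follows that
\begin{equation}\label{eqn:energy}
\E\mathcal E_u(x)\lesssim\lambda^2a\quad\text{ and }\quad\int\mathcal E_{u_1}\prec\lambda^2a.
\end{equation}
Fix $x$. If $\eta(x)=0$, then $D(x)$ vanishes at all times. Otherwise it never vanishes, since its symbol is $O(|D|)$. Initially $|D|/r\lesssim t^{-3/8}$. Let $\tau$ be the first time at which $|D|/r=t^{-1/8}$, or $u_1$ if there is none. Before $\tau$, the symbols of $D$ and $\mathcal E$ are $O(|D|/r)$ and $O(\mathcal E/r)$.

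For an It\^o process $Y$, let $\mathcal QY$ be its quadratic variation per unit time. Let $\mathcal DY$ be its drift plus $\mathcal E^{-1}$ times its covariation with $\mathcal E$ per unit time. Then $\mathcal Dg(Y)=g'(Y)\mathcal DY+\frac12g''(Y)\mathcal QY$. Before $\tau$, It\^o's formula gives
$$|\mathcal D\log(|D|/r)|+\mathcal Q\log(|D|/r)\lesssim r^{-2}$$
as well as $\mathcal Dr^2=-1+\operatorname{tr}\Sigma+O(|J|/r)$ and $\mathcal Qr^2=4J\cdot\Sigma J$. For $\vartheta=s/r^2=1-|J|^2/r^2\in(0,1]$, we deduce from \eqref{eqn:Sigma} that
\begin{align*}
r^2\,\mathcal D\vartheta&=-(1-\vartheta)-\vartheta\operatorname{tr}\Sigma+O\big(\vartheta\sqrt{1-\vartheta}\big)\leq-c+C\vartheta\sqrt{1-\vartheta},\\
r^2\,\mathcal Q\vartheta&\asymp\vartheta^2(1-\vartheta).
\end{align*}
So for a large constant $K_1$, Young's inequality gives
$$\mathcal De^{-K_1\vartheta}=K_1e^{-K_1\vartheta}\Big(-\mathcal D\vartheta+\frac{K_1}2\mathcal Q\vartheta\Big)\gtrsim r^{-2}.$$
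For a large constant $K_2$, the process $\Theta=\log(|D|/r)-K_2e^{-K_1\vartheta}$ then satisfies $\mathcal D\Theta\leq-r^{-2}$ and $\mathcal Q\Theta\lesssim r^{-2}$. Hence $\mathcal De^{\gamma\Theta}\leq0$ for a small $\gamma=\gamma(p)$.

As $\Theta\leq0$ before $\tau$, the drift of the non-negative process $\mathcal Ee^{\gamma\Theta}$ is at most the absolute value of the drift of $\mathcal E$, whose time integral is negligible. Therefore
$$\E\big[\mathcal E_\tau(|D_\tau|/r_\tau)^\gamma\big]\lesssim\lambda^2a\,t^{-3\gamma/8}.$$
By optional stopping, $\E[\mathcal E_{u_1}\1(\tau<u_1)]\approx\E[\mathcal E_\tau\1(\tau<u_1)]\lesssim\lambda^2a\,t^{-\gamma/4}$. On $\{\tau=u_1\}$ we have $|D|/r\leq t^{-1/8}$. So the integral in the lemma has expectation $O(\lambda^2a\,t^{-\gamma/4})$. By \eqref{eqn:energy} it is also $\prec\lambda^2a$, and interpolation between $L^1$ and $L^q$ with large $q$ completes the proof.
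\end{bew}

\paragraph{Proof of Theorem \ref{thm:response}:} Part a) is contained in Lemma \ref{lem:compare}. For b) we choose $\lambda=t^{\gamma/20}$ and $\varepsilon=\gamma/80$, and we take $\varphi,\widetilde J$ and $\varphi',\widetilde J'$ from Lemma \ref{lem:dual}. At time $u_1$, the field
$$V=(j'-j)/\lambda=\eta+\nabla^\perp(\psi'-\psi)/\lambda$$
is tame by Lemma \ref{lem:J} a), and $V-\eta$ is divergence-free. For $z\in\R^2$ put
$$\delta=\sqrt s+|z-J|+|j-J|+|\widetilde J-J|,\qquad\delta'=|j'-J'|+|\widetilde J'-J'|,$$
and define $\Xi$ by
\begin{equation}\label{eqn:identity}
\lambda V\cdot\nabla f_0(z)=(j'-j)\cdot v+(v'-v)\cdot(j-J)+(\nabla\varphi'-\nabla\varphi)\cdot(z-j)+\Xi.
\end{equation}
We claim that
\begin{equation}\label{eqn:Xi}
|\Xi|\lesssim\Phi(r,\delta)+\Phi(r',\delta')+b(J,J')\min(1,|D|/r).
\end{equation}
To see this, write
$$\Xi=(j'-j)\cdot(\nabla f_0(z)-v)-(v'-v)\cdot(j-J)-(\nabla f(\widetilde J')-\nabla f(\widetilde J))\cdot(z-j).$$
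All points involved lie within distance $\delta+\delta'+|D|$ of $J$. By \eqref{eqn:f0}, \eqref{eqn:b}, and $\delta\geq\sqrt s$, we have $|\nabla f_0(z)-v|\lesssim\Phi(r,\delta)/\delta$. So each of the three products is $O(\Phi(r,\delta+\delta'+|D|))$. Since $|r-r'|\leq|D|$, this proves \eqref{eqn:Xi} if $|D|\leq\delta+\delta'$ or $|D|\geq r/4$. In the remaining case all points lie within distance $r/2$ of $J$. Taylor expansion with the symmetric matrix $M=\nabla^2f(J)$, together with \eqref{eqn:f0}, then gives
$$\Xi=D\cdot M\big((z-J)-(j-J)-(z-j)\big)+O\big(r^{p-2}(\delta+\delta')^2+r^{p-3}|D|^3\big).$$
The first term is zero, and \eqref{eqn:Xi} follows.

We now integrate \eqref{eqn:identity} with respect to an optimal plan. By \eqref{eqn:Xi}, Lemma \ref{lem:J} c), and Lemmas \ref{lem:dual}, \ref{lem:compare}, and \ref{lem:stable},
$$\|\av{\Xi}\|_2\lesssim a\,t^{2\varepsilon}+\lambda^2a\,t^{-\gamma/10}.$$
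By Lemma \ref{lem:sampling} b) and c), the third term on the right-hand side of \eqref{eqn:identity} has a negligible average, because $j-\nabla Z_{u_1}$ is divergence-free. The symbols of $v$ and $v'-v$ have type (I), while those of $j'-j$ and $j-J$ contain only types (II) and (III). So the first two terms are almost martingales. Up to negligible errors, their averages equal the integrals of their initial values, namely $\lambda\int\eta\cdot\nabla f_{s_{u_0}}(\nabla Z_{u_0})$ and zero.

By Taylor's formula, $\nabla f_{s_{u_0}}(\nabla Z_{u_0})-a\nabla Z_{u_0}\prec a\,t^{-1/2}$. The mode $k$ is complete at time $u_0$, so Lemma \ref{lem:sampling} c) gives
$$\int\eta\cdot\nabla Z_{u_0}=\int\eta\cdot\nabla Z_{u_1}\approx\xi_n(g_k)/|k|.$$
Finally, Lemma \ref{lem:sampling} a) allows us to replace $V(x)$ by $V(X)$. Dividing by $\lambda$, we arrive at
$$\big\|\av{V(X)\cdot\nabla f_0(z)}-a\,\xi_n(g_k)/|k|\big\|_2\lesssim a\big(t^{2\varepsilon}/\lambda+\lambda t^{-\gamma/10}+t^{-1/4}\big)\lesssim a\,t^{-\gamma/40},$$
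which is the assertion.\hfill $\Box$

\end{document}
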